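\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\oM}{\overline{M}}
\newcommand{\oN}{\overline{N}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Sheaves on $\bP^2$ and Fano manifolds of index three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The degree and the Hilbert polynomial are determined, in every dimension $4m$, for the Fano manifolds of index three which Flapan, Macr\`i, O'Grady and Sacc\`a found in fixed loci of antisymplectic involutions. These manifolds generalize the cubic fourfold. They are shown to be smoothings of the Donaldson--Uhlenbeck spaces of rank two sheaves on $\bP^2$ with odd first Chern class. Their degrees $3, 232, 69525,\dots$ are therefore the $SO(3)$ Donaldson invariants of $\bP^2$. The existence of a Fano smoothing is proved for rank two sheaves of odd anticanonical degree on any del Pezzo surface.
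\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fano manifolds and hyper-K\"ahler manifolds are linked by many geometric constructions. The lines on a cubic fourfold form a hyper-K\"ahler fourfold \cite{BD}, and its twisted cubics give rise to a hyper-K\"ahler eightfold \cite{LLSvS}. The eightfold carries an antisymplectic involution, and the cubic is recovered as a component of the fixed locus.

Flapan, Macr\`i, O'Grady and Sacc\`a \cite{FMOS1,FMOS2} showed that this is the first member of an infinite series. A manifold $X$ of $K3^{[n]}$-type with a polarization of square $2$ and divisibility $2$ exists for every $n=4m$. It carries an antisymplectic involution, and one component $F$ of the fixed locus is a Fano manifold of dimension $n$ and index three. Their proof uses a degeneration in which the limit of $F$ is reached from $\bP^n$ by a sequence of birational modifications. Zuliani \cite{Zul} obtained the Hodge numbers of $F$ for $n=8$. For general $n$, no projective model of $F$ is available, and to our knowledge even its degree has not been determined.

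Moduli spaces of rank two sheaves on $\bP^2$ with odd first Chern class also have dimension $4m$, and their numerical invariants are well understood. Their Donaldson invariants were computed by wall-crossing \cite{EG,Got96,GNY,KL} and are related to mock modular forms \cite{MO,MW}. Holomorphic Euler characteristics were computed by similar methods \cite{Got20,GY}.

In this note we prove that $F$ degenerates to the Donaldson--Uhlenbeck compactification of this moduli space. The precise statement is Theorem \ref{thm:plane}. It determines the Hilbert polynomial of $F$ in every dimension, and gives the closed formula (\ref{eq:degree}) for the degree. We deduce it from Theorem \ref{thm:smoothing}, which constructs Fano smoothings of Uhlenbeck spaces over del Pezzo surfaces. The idea is to pull the sheaves back to a K3 double cover. The Uhlenbeck space of the cover has a smoothing to which the covering involution extends, and we follow the fixed locus along this smoothing.

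The construction is related to earlier work in several ways:
\begin{itemize}
\item For $m=1$ the Uhlenbeck space is the cubic of singular conics. Its relation to K3 surfaces of degree two is well known \cite{Has}.
\item O'Grady \cite{OG05} obtained antisymplectic involutions by smoothing symmetric powers of a double plane. Proposition \ref{prop:family} applies his idea to sheaves of rank two.
\item We do not use the fact that $F$ is Fano, so the argument gives a second proof of this theorem of \cite{FMOS2}. The other component of the fixed locus is not studied here.
\end{itemize}

Section \ref{sec:canonical} recalls the Uhlenbeck space and computes its canonical class. Section \ref{sec:K3} constructs the family of involutions and describes the singularities which matter for its fixed locus. The smoothing is obtained in Section \ref{sec:smoothing}. Section \ref{sec:fano} specializes to $\bP^2$ and derives the numerical invariants of $F$.

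\section{The canonical class in terms of Donaldson classes}
\label{sec:canonical}

We work over $\mathbb{C}$. Let $M$ be a moduli space of semi-stable sheaves of rank two on a polarized del Pezzo or K3 surface $\Sigma$. We only meet cases in which $\mu$-semi-stability implies $\mu$-stability for all $c_2$. Then $M$ is smooth and projective of the expected dimension. In our cases it has a universal sheaf $\CE$, and the Donaldson class of $\alpha\in H^2(\Sigma)$ is
\[
\mu(\alpha)=\mathrm{pr}_{M*}\Big(\big(c_2(\CE)-\tfrac14c_1(\CE)^2\big)\cdot\alpha\Big)\in H^2(M).
\]
We write $M^\circ$ for the open set of locally free sheaves, and $M^\circ_{(i)}$ for the same space with $c_2$ lowered by $i$. The sheaves $E$ with $E^{\vee\vee}/E$ of length $i$ have codimension $i$, so $M^\circ$ is dense.

By a theorem of Li \cite{Li}, \cite[Section 8.2]{HL}, the Donaldson class of the polarization is semi-ample. It defines a birational morphism $u:M\to\oM$ onto a normal projective variety
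\begin{equation}\label{eq:strata}
\oM=\bigsqcup_{i\geq0}M^\circ_{(i)}\times\Sym^i\Sigma,
\end{equation}
which sends $E$ to $E^{\vee\vee}$ and the cycle of $E^{\vee\vee}/E$. We call $\oM$ the Uhlenbeck space. The $i$-th piece of (\ref{eq:strata}) has codimension $2i$. Along a fibre of $u$ the sheaves are constant away from finitely many points of $\Sigma$, and a $2$-cycle can be moved off these points. Hence
\begin{equation}\label{eq:mufibre}
\mu(\alpha)|_{u^{-1}(p)}=0\qquad\text{for all }\alpha\in H^2(\Sigma,\mathbb{C}),\ p\in\oM.
\end{equation}

Now let $Y$ be a del Pezzo surface. Write $-K_Y=rH$ with $H$ primitive, and choose $c\in\Pic Y$ with $c\cdot H$ odd. Let $N$ be the moduli space of $H$-semi-stable sheaves of rank two with $c_1=c$ and $c_2=k$, which we assume to be non-empty. Every $G\in N$ is $\mu$-stable and has $\Ext^2(G,G)=0$. Thus $N$ is smooth of dimension
\[
n=4k-c^2-3.
\]
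It is connected, because its cohomology is generated by the K\"unneth components of the Chern classes of $\CE$ \cite{Bea}.

The Chern character of $\CE^\vee\otimes\CE$ is $4+(c_1(\CE)^2-4c_2(\CE))$ up to terms of codimension at least four. The Grothendieck--Riemann--Roch theorem therefore gives
\begin{equation}\label{eq:canonical}
K_N=2\mu(K_Y)=-rL_N,\qquad L_N:=2\mu(H).
\end{equation}
So $-K_N$ is nef and big, and $\oN$ is the anticanonical model of $N$. In particular $\oN$ is a Fano variety with Gorenstein canonical singularities, and line bundles on $N$ are determined by their rational first Chern class.

\section{Stable sheaves on K3 double covers and deformation of the involution}
\label{sec:K3}

Let $\pi:S\to Y$ be the K3 double cover branched along a smooth curve $B\in|-2K_Y|$, and let $\iota$ be the covering involution. Throughout this section we assume that $\oN\neq N^\circ$, so that $n\geq4$, and that
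\begin{equation}\label{eq:general}
\Pic S=\pi^*\Pic Y.
\end{equation}
Let $M$ be the moduli space of $\pi^*H$-semi-stable sheaves on $S$ of rank two with $c_1=\pi^*c$ and $c_2=2k$. These sheaves have odd slope $c\cdot H$, whereas all line bundles have even degree. So $\mu$-semi-stability implies $\mu$-stability.

The Mukai vector is $v=(2,\pi^*c,c^2-2k+2)$, whose last entry is odd. By \cite{OG97,Yos}, $M$ is a hyper-K\"ahler manifold of $K3^{[n]}$-type, and $H^2(M,\bZ)$ with its Beauville--Bogomolov form $(\,,)$ is Hodge isometric to $v^\perp$. Under this isometry
\begin{equation}\label{eq:mukai}
\mu(\alpha)=\big(0,\alpha,\tfrac12\,\alpha\cdot\pi^*c\big).
\end{equation}
The morphism $u:M\to\oM$ contracts one prime divisor, which is generically a $\bP^1$-bundle over $M^\circ_{(1)}\times S$. Its class $\delta$ is dual to a multiple of the contracted $\bP^1$. By (\ref{eq:mufibre}) we get an orthogonal decomposition
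\[
H^2(M,\bQ)=\mu\big(H^2(S,\bQ)\big)\oplus\bQ\,\delta.
\]
The involution $\iota$ acts on $M$ and $\oM$. It commutes with $\mu$ and fixes $\delta$. It changes the sign of the symplectic form $\sigma=\mu(\sigma_S)$.

Pull-back by $\pi$ preserves $\mu$-semi-stability, so it defines a morphism $N\to M$. The class $\mu(\pi^*H)$ restricts to $L_N$, and we obtain a finite morphism
\[
j:\oN\to\oM,\qquad j^{-1}(M^\circ)=N^\circ.
\]
For $G,G'\in N$ we have $\Hom(G,G'\otimes K_Y)=0$. Therefore $\Hom(\pi^*G,\pi^*G')=\Hom(G,G')$, and $j$ is injective on $N^\circ$. The $\iota$-invariant part of $\Ext^1(\pi^*G,\pi^*G)$ is $\Ext^1(G,G)$. So $j$ identifies $N^\circ$ with an open subset of the fixed locus of $\iota$ in $M^\circ$.

To deform $\oM$ we use results of Namikawa \cite[Theorem 2.2]{Nam} and Markman \cite{Mar}.

\begin{theorem}\label{thm:NM}
Let $u:M\to\oM$ be a birational morphism from a projective hyper-K\"ahler manifold onto a normal projective variety. Then $u$ extends to a morphism of Kuranishi families over a finite Galois cover $f:\Def(M)\to\Def(\oM)$. The Galois group acts faithfully on $H^2(M)$, compatibly with the period map. It is generated by the reflections in the classes of the prime exceptional divisors of $u$.
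\end{theorem}

In our case the Galois group is generated by the reflection $R$ in $\delta$. The group of birational automorphisms of $M$ is countable, so $\oM$ has no vector fields. Both Kuranishi families are therefore universal. Hence $\iota$ acts on both, and $f$ is equivariant.

\begin{proposition}\label{prop:family}
There is a flat projective family $\CX\to\Delta$ over a disc, with a fibrewise involution $\tau$ and a relatively ample line bundle $\CL$, such that:
\begin{enumerate}
\item $(\CX_0,\tau_0)=(\oM,\iota)$ and $c_1(u^*\CL_0)=\mu(\pi^*H)$;
\item for $t\neq0$, the fibre $\CX_t$ is a smooth deformation of $M$ and $\tau_t$ is antisymplectic;
\item for very general $t$, $\Pic(\CX_t)_\bQ=\mu(\Pic S)_\bQ$.
\end{enumerate}
\end{proposition}

\begin{proof}
We shrink $\Delta$ whenever necessary. By the local Torelli theorem, the periods
\[
\sigma_t=\sigma+t\,\delta-t^2\frac{(\delta,\delta)}{2(\sigma,\bar\sigma)}\,\bar\sigma
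\]
define a disc $\Delta\subset\Def(M)$. We have $\iota^*\sigma_t=-\sigma_{-t}$ and $R\sigma_t=\sigma_{-t}$. So $\iota$ and $R$ both act on $\Delta$ by $t\mapsto-t$, and
\[
\iota f(t)=f(\iota t)=f(Rt)=f(t).
\]
The pull-back $\CX\to\Delta$ of the Kuranishi family of $\oM$ thus has a fibrewise involution $\tau$ extending $\iota$. Its fibres are normal. Let $\CM\to\Delta$ be the deformation of $M$, and let $\tilde u:\CM\to\CX$ be the extension of $u$.

By (\ref{eq:mufibre}) and proper base change, each point of $\oM$ has a neighbourhood in $\CX$ over which all classes $\mu(\alpha)$ vanish. A curve $C\subset\CM_t$ contracted by $\tilde u$ therefore has $\mu(\alpha)\cdot C=0$ for all $\alpha$. It follows that $0=\sigma_t\cdot C=t\,\delta\cdot C$. For $t\neq0$ the class of $C$ would vanish, which is impossible. Hence $\tilde u$ is an isomorphism over $t\neq0$. The sign by which $\tau_t$ acts on the symplectic form can be read off near a point of $M^\circ$, so it is $-1$ for all $t$. This proves (2). A class orthogonal to all $\sigma_t$ is orthogonal to $\sigma$, $\bar\sigma$ and $\delta$, which gives (3).

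The class $\mu(\pi^*H)$ is integral by (\ref{eq:mukai}) and remains of type $(1,1)$, so it comes from a line bundle on $\CM$. By the base point free theorem, all large powers of its restriction to $M$ are pull-backs of very ample line bundles on $\oM$. Their sections extend to $\CM$ by Kawamata--Viehweg vanishing. The resulting morphisms factor through $\CX$ and embed $\CX_0$, hence all nearby fibres. The quotient of two consecutive powers gives $\CL$.
\end{proof}

We also need the action of $\iota$ at a general point of the boundary of $j(\oN)$.

\begin{proposition}\label{prop:tangent}
Let $p=j(G,y)$ with $G\in N^\circ_{(1)}$ and $y\in Y\setminus B$. The $\iota$-invariant part of the Zariski tangent space $T_p\oM$ has dimension $n+1$.
\end{proposition}

\begin{proof}
Put $E=\pi^*G$ and $\pi^{-1}(y)=\{x,x'\}$. The reduced fibre of $u$ over $p$ is
\[
\Phi=\bP(E_x)\times\bP(E_{x'})\cong\bP^1\times\bP^1.
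\]
Let $V$ be a small neighbourhood of $(E,x,x')$ in $M^\circ_{(2)}\times S\times S$. Its tangent space at this point is
\[
T=\Ext^1(E,E)\oplus T_xS\oplus T_{x'}S.
\]
Let $D\to V$ be the $\bP^1\times\bP^1$-bundle of one-dimensional quotients at the two points. Taking kernels maps $D$ to $M$. The bundle and its quotient are recovered from the kernel by taking the double dual, also over Artin rings. So $D$ is a submanifold of $M$, and it has codimension two.

A holomorphic $2$-form on $D$ is a pull-back from $V$. Hence $T_\Phi$ is $\sigma$-orthogonal to $T_D$, and $\sigma$ identifies $T_\Phi$ with the conormal bundle of $D$ along $\Phi$. For the ideal sheaf $I$ of $\Phi$ in $M$ we obtain
\begin{equation}\label{eq:conormal}
0\to\CO(2,0)\oplus\CO(0,2)\to I/I^2\to T^*\otimes\CO_\Phi\to0.
\end{equation}
This sequence splits, since $H^1(T_\Phi)=0$. Therefore $H^1(I^i/I^{i+1})=0$ for all $i$, and the ring $\bigoplus_iH^0(I^i/I^{i+1})$ is generated in degree one. By the theorem on formal functions, it is the associated graded ring of a complete filtration of $\widehat\CO_{\oM,p}$. Consequently
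\[
T_p^*\oM=H^0(\Phi,I/I^2),
\]
compatibly with $\iota$.

The involution exchanges the factors of $\Phi$. It thus exchanges the three-dimensional spaces $H^0(\CO(2,0))$ and $H^0(\CO(0,2))$ in (\ref{eq:conormal}), which contribute three invariants. The invariant part of $T$ is $\Ext^1(G,G)\oplus T_yY$, of dimension $n-2$. The total is $n+1$.
\end{proof}

\section{Smoothing of the Uhlenbeck space $\oN$}
\label{sec:smoothing}

Near $N^\circ$, the fixed locus of $\tau$ is a smooth deformation of $N^\circ$. Its closure could acquire further components or non-normal points in the central fibre. The following theorem shows that, after normalizing the total space, neither happens.

\begin{theorem}\label{thm:smoothing}
Let $Y$ be a del Pezzo surface and let $c\cdot H$ be odd. Then $\oN$ is the central fibre of a flat projective family over a disc whose other fibres $F_t$ are Fano manifolds.

Under the assumptions of Section \ref{sec:K3}, one can take for $F_t$ a connected component of the fixed locus of $\tau_t$ in $\CX_t$. The line bundle $\CL$ then polarizes the family, it induces $L_N$ on $N$, and $\omega_{F_t}\cong\CL^{-r}|_{F_t}$.
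\end{theorem}

\begin{proof}
If $\oN=N^\circ$, then $\oN$ is already a Fano manifold. We suppose that this is not the case, and assume (\ref{eq:general}) until the last step.

The family $\CX\to\Delta$ is smooth along $M^\circ$ and over $t\neq0$. The fixed locus of $\tau$ is smooth over $\Delta$ at these points. Let $\CF$ be its irreducible component containing $N^\circ$, with the reduced structure. It has dimension $n+1$, and its fibres $F_t$ are smooth for $t\neq0$. They are connected, because $\CF$ is irreducible and has a section through a point of $N^\circ$. We embed $\CF$ in $\bP^d\times\Delta$ by a power of $\CL$.

\smallskip
\noindent\emph{Step 1: $F_0=j(\oN)$ as sets.}
The complement of $N^\circ$ in $j(\oN)$ has dimension at most $n-2$. A general linear space $\Lambda\subset\bP^d$ of codimension $n-1$ misses this complement and meets $F_0$ in a curve. The intersections $\Lambda\cap F_t$ are connected for $t\neq0$. Every component of $(\Lambda\times\Delta)\cap\CF$ has dimension at least two, and so dominates $\Delta$. Hence $\Lambda\cap F_0$ is connected.

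Its non-empty subset $\Lambda\cap N^\circ=\Lambda\cap j(\oN)$ is open and closed, so $\Lambda\cap F_0\subset N^\circ$. Each component of $F_0$ has dimension $n$ and meets $\Lambda$. It therefore meets the irreducible open set $N^\circ$, and equals $j(\oN)$. Note that $F_0$ is smooth along $N^\circ$ as a scheme.

\smallskip
\noindent\emph{Step 2: the structure in codimension two.}
Let $Z\subset F_0$ be the complement of $N^\circ$ and of the points of Proposition \ref{prop:tangent}. By (\ref{eq:strata}) it is closed of dimension at most $n-3$. At a point $p$ as in Proposition \ref{prop:tangent} we have
\[
\dim T_p\CF\leq\dim(T_p\CX)^\tau\leq n+2.
\]
As $\CF$ is reduced of pure dimension $n+1$, it is a hypersurface near $p$.

Thus $\CF\setminus Z$ and $F_0\setminus Z$ are local complete intersections. Both are smooth in codimension one, hence normal. The sheaf
\[
A=\omega_{\CF/\Delta}\otimes\CL^r
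\]
is invertible on $\CF\setminus Z$. It is trivial on $N^\circ$ by (\ref{eq:canonical}), and therefore on $F_0\setminus Z$ by normality.

\smallskip
\noindent\emph{Step 3: $F_t$ is Fano.}
A general linear space of codimension $n-2$ misses $Z$. It cuts out a flat projective family of surfaces in $\CF\setminus Z$, and $A$ is trivial on the central one. Intersection numbers are constant in this family, so on $F_t$ we have
\[
A\cdot\CL^{n-1}=A^2\cdot\CL^{n-2}=0.
\]
By the Hodge index theorem, $A$ is numerically trivial on $F_t$ for $t\neq0$. Hence $F_t$ is Fano, and then $A|_{F_t}$ is trivial.

\smallskip
\noindent\emph{Step 4: the central fibre is normal.}
Let $\CF'$ be the normalization of $\CF$, which differs from $\CF$ at most over $Z$. Its central fibre $F_0'$ is a generically reduced Cartier divisor in a normal space, so it is reduced. It is irreducible by Step 1, and its normalization is $\oN$.

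Extend $A$ to a reflexive sheaf on $\CF'$. Its direct image on $\Delta$ is free of rank one. By Step 3 a generator has no zeros on the fibres with $t\neq0$. It does not vanish along $F_0'$ either, since it would then be divisible by $t$. So $\omega_{\CF'}\cong\CL^{-r}$ is invertible.

The morphism $\CF'\to\Delta$ is smooth at all points of codimension one of $F_0'$. Hence the different of the pair $(\CF',F_0')$ on $\oN$ is zero. Since $\oN$ has canonical singularities, inversion of adjunction shows that the pair is purely log terminal, and this implies that $F_0'$ is normal \cite[Theorems 4.9 and 4.16]{Kol}. These two statements rest on relative Kawamata--Viehweg vanishing and hold also over a disc. We conclude that $F_0'\cong\oN$, and $\CF'\to\Delta$ is the required family.

\smallskip
\noindent\emph{Step 5: arbitrary $Y$.}
By the local Torelli theorem, $(S,\iota)$ has a deformation $(S_s,\iota_s)$ over a disc such that $\Pic S_s$ is the invariant lattice for very general $s$. An invariant line bundle can be linearized so that $\iota_s$ acts trivially along the connected ramification curve, and it then descends. Hence the del Pezzo surfaces $Y_s=S_s/\iota_s$ satisfy (\ref{eq:general}) for very general $s$.

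The spaces $N_s$ form a smooth family. By Kawamata--Viehweg vanishing, their anticanonical models $\oN_s$ form a flat family. Fix a large multiple of the anticanonical class which embeds them. The same multiple embeds any small deformation of $\oN_s$, since $\oN_s$ is Gorenstein and the higher cohomology vanishes. For very general $s$, the Hilbert point of $\oN_s$ thus lies in the closure of the locus of smooth varieties. The same then holds for $s=0$. Nearby smooth varieties are Fano because ampleness is an open condition.
\end{proof}

\section{Fano manifolds of index three}
\label{sec:fano}

We now take $Y=\bP^2$. Subsection \ref{sec:FMOS} recalls the manifolds of \cite{FMOS1,FMOS2}. Subsection \ref{sec:identify} identifies them with the smoothings of Theorem \ref{thm:smoothing}, and Subsection \ref{sec:numbers} gives their numerical invariants.

\subsection{The fixed components}\label{sec:FMOS}

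Let $X$ be a hyper-K\"ahler manifold of $K3^{[n]}$-type. Let $L$ be an ample line bundle with $(L,L)=2$ and $(L,H^2(X,\bZ))=2\bZ$. Such pairs exist exactly for $n=4m$, and for each $m$ they form one connected family \cite{Apo}. There is a unique involution $\tau$ of $X$ with
\[
\tau^*x=-x+(x,L)\,L,\qquad x\in H^2(X,\bZ).
\]
The following facts are proved in \cite{FMOS1,FMOS2}. The fixed locus of $\tau$ has two connected components. One of the two lifts of $\tau$ to an involution of $L$ acts trivially on $H^0(X,L)$. This lift acts on the fibres of $L$ by $+1$ along one component and by $-1$ along the other. The latter component is the Fano manifold $F$.

\subsection{Degeneration to sheaves on $\bP^2$}\label{sec:identify}

Let $H$ be the class of a line. Let $N_m$ be the moduli space of stable sheaves on $\bP^2$ of rank two with $c_1=H$ and $c_2=m+1$. It has dimension $4m$, and $N_0$ is the point $T_{\bP^2}(-1)$.

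\begin{theorem}\label{thm:plane}
For every $m\geq1$, the Uhlenbeck space $\oN_m$ is a flat limit of the Fano manifolds $F$ of dimension $4m$, and $L|_F$ specializes to $2\mu(H)$. For every pair $(X,L)$ as above and every $i\geq0$,
\begin{equation}\label{eq:main}
h^0(F,L^i)=\chi\big(N_m,2i\,\mu(H)\big),\qquad
\int_Fc_1(L)^{4m}=2^{4m}\int_{N_m}\mu(H)^{4m}.
\end{equation}
\end{theorem}

\begin{proof}
Choose $B$ very general, so that $\Pic S=\bZ h$ with $h=\pi^*H$. The space $N_m$ contains subsheaves of $T_{\bP^2}(-1)$ of colength $m$, so the assumptions of Section \ref{sec:K3} hold. We have
\[
v=(2,h,1-2m),\qquad\mu(h)=(0,h,1).
\]
The class $\mu(h)$ has square $2$. It pairs evenly with $v^\perp$, because $v+\mu(h)$ is divisible by $2$. So $(\CX_t,\CL_t)$ is a pair as in Subsection \ref{sec:FMOS} for $t\neq0$. For very general $t$ it has Picard number one, and the antisymplectic involution $\tau_t$ acts by $-1$ on $\CL_t^\perp$. Hence $\tau_t$ is the involution of Subsection \ref{sec:FMOS} for all $t\neq 0$. It remains to decide which of the two components is $F_t$.

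Let $\ell\subset\bP^2$ be a general line and $\Gamma=\pi^{-1}(\ell)$. This is a curve of genus two with $K_\Gamma=h|_\Gamma$. Let $\xi$ be a non-trivial $2$-torsion line bundle on $\Gamma$ with an $\iota$-linearization. For $E\in M$ we have $\chi(E|_\Gamma\otimes\xi)=0$. By the Grothendieck--Riemann--Roch theorem, $u^*\CL_0$ is the line bundle with fibres
\[
\det R\Gamma(\Gamma,E|_\Gamma\otimes\xi)^{-1}.
\]
It has a canonical section $\vartheta$, which is non-zero exactly where the cohomology vanishes. Functoriality gives a lift of $\iota$ to this line bundle which fixes $\vartheta$.

The eigensheaves of $\pi_*\xi$ are $\CO_\ell(-1)$ and $\CO_\ell(-2)$. For $E=\pi^*G$, the two eigenspaces of $\iota$ in the complex are therefore $R\Gamma(G(-1)|_\ell)$ and $R\Gamma(G(-2)|_\ell)$. Their Euler characteristics are $1$ and $-1$. So the lift acts by $-1$ on the fibres along $N_m^\circ$.

We claim that $\vartheta\neq0$ for a suitable $\xi$. Let $W\subset S\setminus\Gamma$ consist of three points with distinct collinear images in $\bP^2$. Then $h^1(I_W(h))=1$, and there is a non-split extension
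\[
0\to\CO_S\to E_1\to I_W(h)\to0.
\]
The group $\Ext^1(I_W(h),\CO_S(-h))$ is dual to $H^1(I_W(2h))=0$. So the extension restricts to a non-zero class
\[
e\in H^1(\Gamma,K_\Gamma^{-1})=H^0(\Gamma,K_\Gamma^2)^*.
\]
Let $s_\xi$ generate $H^0(K_\Gamma\otimes\xi)$. The squares $s_\xi^2$ are the binary quadrics vanishing at two of the six branch points, and they span $H^0(K_\Gamma^2)$. Choose $\xi$ with $e(s_\xi^2)\neq0$. Then the connecting map $H^0(K_\Gamma\otimes\xi)\to H^1(\xi)$ is bijective, and $H^0(E_1|_\Gamma\otimes\xi)=0$.

This vanishing excludes a saturated subsheaf $\CO_S(ah)\subset E_1^{\vee\vee}$ with $a\geq1$, so $E_1$ is $\mu$-stable. It has $c_2=3$. A subsheaf $E\subset E_1$ of colength $2m-1$, with quotient supported away from $\Gamma$, is a point of $M$ with $\vartheta(E)\neq0$. This proves the claim.

Since $H^1(\oM,\CO)=0$, the lift extends to an involution of $\CL$ over $\tau$. Since $H^1(\oM,\CL_0)=0$, the section $\vartheta$ extends to $\CX$, and we can average the extension. So on $\CX_t$ our lift fixes a non-zero section, and it must be the lift which acts trivially on $H^0(\CX_t,\CL_t)$. It acts by $-1$ along the connected space $\CF$. Hence $F_t$ is the component $F$.

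The first assertion now follows from Theorem \ref{thm:smoothing}. Flatness and the rationality of the singularities of $\oN_m$ give $\chi(F_t,\CL^i)=\chi(N_m,2i\mu(H))$. Kodaira vanishing and comparison of leading coefficients yield (\ref{eq:main}) for $F_t$. The pairs $(X,L)$ form a connected family in which $F$ varies smoothly, so (\ref{eq:main}) holds for all of them.
\end{proof}

Every section of $L$ on $X$ vanishes along $F$. The restriction $L|_F$ nevertheless has many sections.

\begin{proposition}
For a general pair $(X,L)$, the line bundle $L|_F$ is globally generated.
\end{proposition}

\begin{proof}
Each double line $2\ell$ defines a section of $2\mu(H)$ on $N_m$, which is non-zero at $G$ if $H^0(G(-1)|_{2\ell})=0$. Hulek \cite{Hul} proved that a stable bundle $G$ with $c_1=H$ satisfies this condition for general $\ell$. Apply his result to $G^{\vee\vee}$, and choose $\ell$ away from the singular points of $G$. This shows that $\CL$ is globally generated on $\oN_m$. Its sections extend to $\CF'$ because $H^1(\oN_m,\CL)=0$, and global generation is an open condition.
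\end{proof}

\subsection{Generating functions for the invariants of $F$}\label{sec:numbers}

The right hand sides of (\ref{eq:main}) are the ordinary and the $K$-theoretic Donaldson invariants of $\bP^2$, so we can quote the known formulas for them. Define
\begin{gather*}
\theta_2=\sum_{i\in\bZ}q^{(i+\frac12)^2},\qquad
\theta_3=\sum_{i\in\bZ}q^{i^2},\qquad
\theta_4=\sum_{i\in\bZ}(-1)^iq^{i^2},\\
U=\frac{\theta_2^4+\theta_3^4-1}{24}+\sum_{i\geq1}\frac{i\,q^{2i}}{1-q^{2i}},\qquad
P_m(b)=\sum_{i=0}^{2m}\frac{(4m)!}{i!\,(4m-2i)!}\,b^{4m-2i}(-4U)^i.
\end{gather*}
G\"ottsche's formula for the Donaldson invariants \cite{Got96,GNY} then gives
\begin{equation}\label{eq:degree}
\int_Fc_1(L)^{4m}=\operatorname*{Coeff}_{q^0}\Bigg[\theta_4^8\Big(\frac{2}{\theta_2\theta_3}\Big)^{4m+3}
\sum_{\substack{0<b<2a\\ b\ \mathrm{odd}}}(-1)^{a+\frac{b+1}{2}}\,q^{a^2-\frac{b^2}{4}}\,P_m(b)\Bigg].
\end{equation}
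The integers $(a,b)$ label the walls on the blow-up of $\bP^2$ between the fibre class and $H$. Only finitely many contribute for each $m$. The anticanonical degree of $F$ is $3^{4m}$ times (\ref{eq:degree}).

Write $F_{4m}$ for the manifold $F$ of dimension $4m$. The formulas of G\"ottsche and Yuan \cite{GY} and of G\"ottsche \cite{Got20} give
\[
1+\sum_{m\geq1}h^0(F_{4m},L)\,t^m=\frac{1}{(1-t)^6},\qquad
1+\sum_{m\geq1}h^0(F_{4m},L^2)\,t^m=\frac{1+6t+t^3}{(1-t)^{15}}.
\]
In particular $h^0(F_{4m},L)=\binom{m+5}{5}$. Table \ref{tab:inv} contains the first values. Its first row agrees with the cubic fourfold.

\begin{table}[h]
\begin{tabular}{rrrr}
$\dim F$ & degree of $L$ & $h^0(F,L)$ & $h^0(F,L^2)$\\ \hline
4 & 3 & 6 & 21\\
8 & 232 & 21 & 210\\
12 & 69525 & 56 & 1401
\end{tabular}
\medskip
\caption{Invariants of the Fano manifolds $F$ for $1\leq m\leq3$.}
\label{tab:inv}
\end{table}

\appendix

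\section{Explicit expressions for $m\leq3$}

To evaluate (\ref{eq:degree}) for $m\leq3$ one needs the expansions
\begin{align*}
\tfrac12\theta_2\theta_3&=q^{1/4}(1+2q+q^2+2q^3+\dots),\\
\theta_4^8&=1-16q+112q^2-448q^3+\dots,\\
U&=q+2q^2+4q^3+\dots.
\end{align*}
Taking the walls in the order $(a,b)=(1,1),(2,3),(3,5),(4,7),(2,1)$, the contributions for $m=1,2,3$ are
\begin{align*}
3&=-78+81,\\
232&=22221-412614+390625,\\
69525&=-11615870+2557116945-16386718750+13841287201-1.
\end{align*}
By Serre duality, the numerator of the Hilbert series of $F_{4m}$ is palindromic of degree $4m-2$. For the eightfold it is thus fixed by the second row of Table \ref{tab:inv}:
\[
\sum_{i\geq0}h^0(F_8,L^i)\,t^i=\frac{1+12t+57t^2+92t^3+57t^4+12t^5+t^6}{(1-t)^9}.
\]

\end{document}
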